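\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tb}{\tilde{\beta}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Chaotic temperature dependence of domain walls\\
in the Edwards--Anderson spin glass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in the nearest-neighbour Gaussian Edwards--Anderson model, in any
dimension $d\ge2$, the domain walls at any two different temperatures have
asymptotically zero mean overlap. In a box of side $L$ a change of temperature
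of size $L^{-1/2+\eps}$ is enough, and the energy and entropy of a wall exceed
its free energy by a factor of at least $L^{1/2-\eps}$ in root mean square.
\end{abstract}

\section{Introduction}

When an ordered ferromagnet is warmed a little, its magnetization pattern fades
but keeps its shape. Spin glasses are expected to behave differently. According
to Fisher and Huse \cite{FH} and Bray and Moore \cite{BM} (see also
\cite{MBK,NS}), the free energy of a domain wall is the small difference of a
much larger energy and a much larger entropy term. An arbitrarily small change
of temperature should then rearrange the walls on large scales, just as a random
perturbation of the couplings of comparable size does. These predictions have
numerical support \cite{ABM,SHYT,KK}.

With this picture as their motivation, van Enter and Ruszel \cite{ER}
constructed a deterministic model whose Gibbs measures fail to converge as the
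temperature tends to zero. Examples with finitely many spin values followed
\cite{CH,CRL1,GST}, and so did an example at positive temperature, for geometric
Gibbs states of quadratic-like maps \cite{CRL2}. All these systems are built for
the purpose. Among disordered systems, temperature chaos has been proved for
mean-field spin glasses \cite{P,AL}, where it can also fail \cite{S}, and for
the continuum directed polymer at widely separated temperatures \cite{GGH}. For
the Edwards--Anderson (EA) model, Chatterjee \cite{C} proved that the ground
state is chaotic under a random perturbation of the couplings, and Chen, Kim and
Sen \cite{CKS} extended this to all temperatures. Their proofs rest on the
independent randomness which the perturbation brings in. A change of temperature
brings in none, and we know of no earlier proof of the predictions about
temperature for the EA model on the full cubic lattice.

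Here we treat that model, with Gaussian couplings, in every dimension $d\ge 2$
and at every positive temperature. We show that the wall created by antiperiodic
boundary conditions decorrelates completely under any fixed change of
temperature, and that it is also uncorrelated with the wall of the ground state.
At the level of exponents, the decorrelation sets in no later than it does under
a perturbation of the couplings. We prove the cancellation between energy and
entropy. Finally we show that, if there is spin-glass order, two-point functions
have diverging mean total variation on every interval of temperatures in the
ordered phase.

The first two results are unconditional. We do not prove that a spin-glass phase
exists. We also fall short of the strongest form of the conjecture, which says
that the {\em site} overlap between two temperatures vanishes.

\section{Notation and Results}

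Let $d\ge2$, let $L\ge4$ be even, and let $\cE$ be the set of the $N=dL^d$
nearest-neighbour bonds of the torus $(\Z/L\Z)^d$. The spins take the values
$\pm1$, and $\sigma_e=\sigma_x\sigma_y$ for $e=\{x,y\}$. The couplings $J_e$ are
independent with the standard Gaussian law $\gamma$, and $\E$ is the average over
them. The periodic and antiperiodic Hamiltonians are
\begin{equation*}
H=-\sum_{e\in\cE}J_e\sigma_e,\qquad H^*=-\sum_{e\in\cE}J_e\vartheta_e\sigma_e ,
\end{equation*}
where $\vartheta_e=-1$ on the bonds between the planes $x_1=0$ and $x_1=1$, and
$\vartheta_e=1$ elsewhere. We write $Z,Z^*$ for the partition functions and
$\langle\cdot\rangle_\beta,\langle\cdot\rangle^*_\beta$ for the Gibbs averages.
Put
\begin{equation*}
X_\beta=\log\frac{Z}{Z^*},\qquad
w_e(\beta)=\langle\sigma_e\rangle_\beta-\langle\vartheta_e\sigma_e\rangle^*_\beta
=\frac1\beta\frac{\partial X_\beta}{\partial J_e}.
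\end{equation*}
The vector $w(\beta)\in\R^{\cE}$ is the {\em domain wall}. For $\beta=\infty$ we
define it from the two ground states. It then equals $\pm2$ on the bonds which
are satisfied in exactly one of them, and $0$ on all others. The free energy,
energy and entropy of the wall are given by
\begin{equation*}
\Delta F=X_\beta/\beta,\qquad \Delta E=\partial_\beta X_\beta=\sum_eJ_ew_e,\qquad
T\Delta S=\Delta E-\Delta F,
\end{equation*}
and its mean area is measured by $A(\beta)=\E|w(\beta)|^2$. This is positive,
because $\Delta F$ is not constant in $J$ (consider couplings supported on one
winding loop).

We compare two normalized overlaps. With $J'$ an independent copy of $J$ and
$J^t=e^{-t}J+\sqrt{1-e^{-2t}}J'$, let
\begin{equation*}
q_T(\beta,\tb)=\frac{\E\,[w(\beta)\cdot w(\tb)]}{\sqrt{A(\beta)A(\tb)}},\qquad
q_J(\beta,t)=\frac{\E\,[w(\beta;J)\cdot w(\beta;J^t)]}{A(\beta)} .
\end{equation*}
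In $q_T$ the couplings are the same and the temperatures differ. In $q_J$ the
couplings are perturbed by an amount of order $\sqrt t$. Of course
$q_T(\beta,\beta)=q_J(\beta,0)=1$.

Throughout, $I=[\beta_-,\beta_+]$ is a compact interval in $(0,\infty)$.

\begin{theorem}\label{main}
For all $\delta,\eps>0$ there are $c,C>0$, depending only on $d,I,\delta,\eps$,
such that for all $L$ and all $\beta,\tb\in I$, with $t=c|\beta-\tb|^{2+\eps}$,
\begin{equation}\label{mainineq}
|q_T(\beta,\tb)|\le\delta+C\sqrt{q_J(\beta,t)}\le\delta+Ce^{-t(L-1)/2}.
\end{equation}
In particular, for every $\eps>0$, $q_T(\beta,\tb)\to0$ as $L\to\infty$,
uniformly over $\beta,\tb\in I$ with $|\beta-\tb|\ge L^{-1/2+\eps}$. Moreover
$q_T(\beta,\infty)\to0$, uniformly over $\beta\in I$.
\end{theorem}

Along any sequence of distinct temperatures, however fast it converges, the
normalized walls thus become an orthonormal sequence as $L\to\infty$.

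\begin{theorem}\label{entropy}
Let $\eps>0$. For all large $L$, all $\beta\in I$ and all $\lambda\in\R$,
\begin{equation*}
\E(\Delta E-\lambda\,\Delta F)^2\ \ge\ L^{-\eps}A(\beta)\ \ge\
L^{1-\eps}\,\E(\Delta F)^2 .
\end{equation*}
\end{theorem}

The case $\lambda=1$ says that the entropy of a wall is at least the square root
of its area, up to a factor $L^{-\eps/2}$. This is the central assumption of
\cite{FH,BM}.

\begin{theorem}\label{variation}
Let $\eps,b>0$. For all large $L$, all $\beta\in I$ and all sites $x,y$ at graph
distance $r\ge(\log L)^2$,
\begin{equation*}
\E\,\bigl|\partial_\beta\langle\sigma_x\sigma_y\rangle_\beta\bigr|\ \ge\
L^{-\eps}\sqrt r\;\E\langle\sigma_x\sigma_y\rangle_\beta^2-L^{-b}.
\end{equation*}
\end{theorem}

Suppose that there is spin-glass order in $I$, in the sense that
$\int_IL^{-2d}\sum_{x,y}\E\langle\sigma_x\sigma_y\rangle_\beta^2\,d\beta$ stays
bounded away from zero. Integrating Theorem \ref{variation}, we find that the
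total variation of $\beta\mapsto\langle\sigma_x\sigma_y\rangle_\beta\in[-1,1]$
on $I$, averaged over $x$, $y$ and the disorder, is at least $L^{1/2-o(1)}$.

\medskip

The proofs start from one observation. As a function of a single coupling, a
Gibbs average is rational in $e^{-2\beta J_e}$, and its pole lies in a bounded
part of the negative axis, away from zero. Functions of this kind which belong
to different temperatures cannot be too close to each other. On the other hand,
gauge symmetry forces every term in the orthogonal expansion of $X_\beta$ to
involve at least $L$ couplings. We will show that the small losses of
correlation at these couplings multiply.

Constants $c,C$ may change from line to line. They never depend on $L$ or on the
choice of temperatures in $I$.

\bigskip
\noindent{\bf Gauge symmetry.}
We begin with the argument of \cite{C,CKS}. Expand
$X_\beta=\sum_\alpha\hat X_\alpha H_\alpha$ in orthonormal Hermite polynomials.
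Reversing all couplings between the planes $x_1=k$ and $x_1=k+1$ exchanges $Z$
and $Z^*$, for each of the $L$ values of $k$. Hence $\hat X_\alpha=0$ unless
$\alpha$ has odd degree on each of these $L$ disjoint sets of bonds, and then
$|\alpha|\ge L$. It follows that
\begin{equation}\label{gauge}
\begin{split}
\beta^2A(\beta)&=\sum_\alpha|\alpha|\hat X_\alpha^2\ \ge\ L\,\E X_\beta^2,\\
q_J(\beta,t)&=\frac{\sum_\alpha|\alpha|e^{-t(|\alpha|-1)}\hat X_\alpha^2}
{\sum_\alpha|\alpha|\hat X_\alpha^2}\ \le\ e^{-t(L-1)} .
\end{split}
\end{equation}
This gives the second inequality in both Theorem \ref{main} and Theorem
\ref{entropy}.

\bigskip
\noindent{\bf A test function.}
Differentiating a function of $e^{-2\beta y}$ with respect to $\beta$ produces a
factor $y$. The next lemma, an estimate of M\"untz type, shows that this factor
can be detected at little cost in the tail of the Gaussian law.

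\begin{lemma}\label{kernel}
Fix an integer $j\ge1$ and $\rho>0$. For all sufficiently small $\eta>0$ and all
$\beta\in I$ there is a function $\xi$ supported in $[R,R+4]$, where
$R=(\log\frac1\eta)^{1/3}$, such that $\int\xi\,d\gamma=0$,
$\|\xi\|_\infty\le e^{CR^2}=\eta^{-o(1)}$, and
\begin{equation*}
\Bigl|\int\xi(y)\bigl[P(e^{-2\beta y})+y\,Q(e^{-2\beta y})\bigr]\gamma(dy)-Q_j\Bigr|
\le\eta\,(\sup|P|+\sup|Q|)
\end{equation*}
for all functions $P$ and $Q=\sum_lQ_lz^l$ holomorphic in the disc $|z|<\rho$.
\end{lemma}

\begin{proof}
Let $m=\lceil R^2/\beta_-\rceil\ge j$ and $\omega=e^{-2\beta/m}$, and put
\begin{equation*}
\pi(u)=(u-\omega^j)\prod_{0\le l\le m,\ l\ne j}(u-\omega^l)^2
=\sum_{i=0}^{2m+1}\pi_iu^i .
\end{equation*}
Then $\sum_i|\pi_i|\le2^{2m+1}$. Since $|\omega^j-\omega^l|\ge c|j-l|/m$, we also
have $\pi'(\omega^j)\ge(c^mj!(m-j)!/m^m)^2\ge C^{-m}$. Let
$B(p)=\int_R^{R+1}e^{-py}dy$ and
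\begin{equation*}
\psi=\frac1\nu\sum_i\pi_i\,1_{[R+i/m,\ R+1+i/m]},\qquad
\nu=\frac{\omega^j}{m}\,\pi'(\omega^j)B(2\beta j).
\end{equation*}
The Laplace transform of $\psi$ is $\nu^{-1}\pi(e^{-p/m})B(p)$. Evaluating it and
its derivative at $p=2\beta l$ gives, for $0\le l\le m$,
\begin{equation*}
\int\psi(y)e^{-2\beta ly}dy=0,\qquad \int\psi(y)\,y\,e^{-2\beta ly}dy=1_{\{l=j\}}.
\end{equation*}
Moreover $|\psi|\le C^me^{2\beta jR}$. On the support of $\psi$, the Taylor
remainder of $P$ after degree $m$ is at most
$2(e^{-2\beta R}/\rho)^{m+1}\sup|P|$, and likewise for $Q$. The error is
therefore at most $\sup|P|+\sup|Q|$ times
\begin{equation*}
C^mR\,e^{-2\beta R(m+1-j)}\le e^{-\beta Rm}\le e^{-R^3}=\eta ,
\end{equation*}
once $R$ is large. Let $\xi$ be $\psi$ divided by the Gaussian density.
\end{proof}

\bigskip
\noindent{\bf The couplings at one site.}
Call a site even if the sum of its coordinates is even. The sets of $2d$ bonds
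at the even sites, which we call {\em stars}, partition $\cE$. Let
$\cH=L^2(\gamma^{\otimes 2d})$, with norm $\|\cdot\|$, and let $\cH_0$ be its
subspace of functions of mean zero. Let $\cN$ be the Ornstein--Uhlenbeck operator
on $\cH$, which multiplies a Hermite polynomial by its degree.

Fix an even site $v$ and all couplings outside its star, and denote the couplings
in the star by $y\in\R^{2d}$. Up to an additive constant, $X_\beta$ is then equal
to
\begin{equation}\label{shape}
g(y)=\log\frac{P_a(y)}{P_{a^*}(y)},\qquad
P_a(y)=\sum_{s\in\{\pm1\}^{2d}}a(s)e^{\beta y\cdot s}.
\end{equation}
Here $a$ and $a^*$ are the laws of $(\sigma_e)_{e\ni v}$ and
$(\vartheta_e\sigma_e)_{e\ni v}$ in the two systems with $y=0$. Flipping
$\sigma_v$ shows that they are invariant under $s\mapsto-s$. We define
$\cS_\beta\subset\cH_0$ as the linear span of the functions $g-\int g\,
d\gamma^{\otimes2d}$, where $a,a^*$ run over all probability vectors with this
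symmetry.

Single out a coordinate $y_i$, call the remaining ones $\hat y$, and put
$z=e^{-2\beta y_i}$. We can write $P_a=e^{\beta y_i}(P_a^++P_a^-z)$. Since
$a(s_i=\pm1)=\frac12$, both $P_a^\pm$ lie between $\frac12e^{-\beta|\hat y|_1}$
and $\frac12e^{\beta|\hat y|_1}$. With $\kappa=P_a^-/P_a^+$, and $\kappa^*$
defined likewise,
\begin{equation}\label{rational}
\partial_ig=\frac{2\beta(\kappa^*-\kappa)\,z}{(1+\kappa z)(1+\kappa^*z)},\qquad
e^{-2\beta|\hat y|_1}\le\kappa,\kappa^*\le e^{2\beta|\hat y|_1}.
\end{equation}
Let $\rho(\hat y)=\frac12e^{-2\beta_+|\hat y|_1}$ and
\begin{equation*}
U_\rho=\{|z|<\rho\}\cup\{|\arg z|<2\pi/3\},\qquad
\|p\|_\rho^2=\int_{U_\rho}|p(z)|^2\,\frac{d^2z}{|z|^2}.
\end{equation*}
By \eqref{rational}, every $h\in\cS_\beta$ satisfies
$\partial_ih=p_{i,\hat y}(e^{-2\beta y_i})$ with $p_{i,\hat y}$ holomorphic in
$U_{\rho(\hat y)}$. We give $\cS_\beta$ the inner-product norm
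\begin{equation*}
\tn{h}^2=\|\nabla h\|^2+\sum_{i=1}^{2d}\int\|p_{i,\hat y}\|^2_{\rho(\hat y)}\;
\gamma^{\otimes(2d-1)}(d\hat y).
\end{equation*}
This norm does not see additive constants.

\begin{lemma}\label{star}
Let $g$ be as in \eqref{shape} and let $D=\sum_s|a(s)-a^*(s)|$. Then
\begin{equation*}
\tn{g}+\|\cN g\|+\bigl\|\,|y|\,\nabla g\bigr\|\le CD,\qquad
D^2\le C\inf_{u\in\R}\int_{[-1,1]^{2d}}(g-u)^2dy .
\end{equation*}
In particular $\tn{g}^2+\|\cN g\|^2\le C\Var g$.
\end{lemma}

\begin{proof}
By symmetry $P_a,P_{a^*}\ge1$. Their derivatives of order at most two are bounded
by $Ce^{C|y|}$, and those of $P_a-P_{a^*}$ by $CDe^{C|y|}$. So the first and
second derivatives of $g$ are bounded by $CDe^{C|y|}$. In the same way
$|\kappa-\kappa^*|\le CDe^{C|\hat y|}$. On $U_{\rho(\hat y)}$ we have
$|1+\kappa z|\ge\frac13(1+\kappa|z|)$, so the function in \eqref{rational} is
bounded there by $CDe^{C|\hat y|}|z|/(1+|z|)^2$. Integration gives the first
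inequality.

For the second we may take $u$ in the range of $g$ on the cube, so that
$|u|\le C$. Then $|P_a-e^uP_{a^*}|\le C|g-u|$ on the cube. The functions
$e^{\beta y\cdot s}$ are linearly independent there, uniformly in $\beta\in I$ by
compactness. Hence $D_u=\sum_s|a(s)-e^ua^*(s)|$ satisfies
$D_u^2\le C\int(g-u)^2dy$. Finally $|1-e^u|\le D_u$, so $D\le2D_u$.
\end{proof}

At zero temperature, a bond with $y_i>|\hat y|_1$ is satisfied in both ground
states, so $w_e(\infty)=0$ on it. Accordingly, let $\cS_\infty$ be the closed
subspace of those functions in $\cH_0$ which, for every $i$, do not depend on
$y_i$ in the region $y_i>|\hat y|_1$. As a function of one star, the difference
of the two ground-state energies is a constant plus an element of $\cS_\infty$.

We can now say in what sense different temperatures are separated.

\begin{lemma}\label{separation}
For all $\Lambda\ge1$ and $\eps>0$ there is $c>0$ with the following property.
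If $\beta\in I$, $h\in\cS_\beta$, $\tn h^2\le\Lambda$ and $\|h\|\ge\frac12$, then

\noindent{\rm (a)} $\|h-\tilde h\|\ge c|\beta-\tb|^{1+\eps}$ for all $\tb\in I$
and all $\tilde h\in\cS_{\tb}$ with $\tn{\tilde h}^2\le\Lambda$;

\noindent{\rm (b)} $\|h-\tilde h\|\ge c$ for all $\tilde h\in\cS_\infty$.
\end{lemma}

\begin{proof}
We may assume $\eps\le\frac12$. Suppose that (a) fails. Then there are
$\beta_n\ne\tb_n$ and functions $h_n,\tilde h_n$ as in the statement with
\begin{equation}\label{tooclose}
\|h_n-\tilde h_n\|\le\tfrac1n|\Delta_n|^{1+\eps},\qquad\Delta_n=\tb_n-\beta_n .
\end{equation}
A set of mean-zero functions with $\|\nabla h\|$ bounded is precompact in $\cH$,
as one sees from the Hermite expansion. So, along a subsequence,
$\beta_n\to\beta$, $\tb_n\to\tb$, and $h_n,\tilde h_n\to h$, where $h\in\cH_0$ is
not zero.

As $h$ is not constant, there are an index $i$ and a bounded function
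$\varphi(\hat y)$ of compact support such that
$k(y_i)=\int h\varphi\,d\gamma^{\otimes(2d-1)}$ is not constant. Define
$k_n,\tilde k_n$ in the same way from $h_n,\tilde h_n$. Then
$\|k_n-\tilde k_n\|\le C\|h_n-\tilde h_n\|$ and
\begin{equation*}
k_n'(y)=p_n(e^{-2\beta_ny}),\qquad\tilde k_n'(y)=\tilde p_n(e^{-2\tb_ny}).
\end{equation*}
Here $p_n,\tilde p_n$ are holomorphic in $U_\rho$, with $\rho$ the minimum of
$\rho(\hat y)$ on the support of $\varphi$. They vanish at $0$, and they are
bounded in the norm $\|\cdot\|_\rho$. Along a further subsequence they converge
locally uniformly in $U_\rho$ to functions $p,\tilde p$ of finite norm, and
\begin{equation}\label{twoperiods}
k'(y)=p(e^{-2\beta y})=\tilde p(e^{-2\tb y}),\qquad p,\tilde p\not\equiv0 .
\end{equation}

Suppose first that $\beta\ne\tb$, say $\beta<\tb$. Compare the two expansions of
\eqref{twoperiods} in exponentials, for large $y$. The $j$-th Taylor coefficient
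of $p$ must vanish unless $j\beta/\tb$ is an integer. If $\beta/\tb$ is
irrational, this gives $p\equiv0$. Otherwise $\beta/\tb$ has a denominator
$l\ge2$ in lowest terms, and near $0$ the function $p$ is invariant under
rotation by $2\pi/l$. The rotated copies of $U_\rho$ cover the plane, and their
intersections are star-shaped about $0$, hence connected. So $p$ extends to an
entire function with the same invariance. Then $p(z)/z$ is entire and square
integrable over the plane, and again $p\equiv0$. This contradicts
\eqref{twoperiods}.

Suppose next that $\beta=\tb$, so that $\Delta_n\to0$. Choose $j\ge1$ such that
the $j$-th Taylor coefficient of $\tilde p$ is not zero. For large $y$ we have,
up to additive constants, $k_n(y)=P_n(e^{-2\beta_ny})$ and
$\tilde k_n(y)=\tilde P_n(e^{-2\tb_ny})$. The functions $P_n,\tilde P_n$ vanish
at $0$, are holomorphic and uniformly bounded in $|z|<\rho/2$, and
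$-2\tb_nz\tilde P_n'(z)=\tilde p_n(z)$. Taylor expansion in the inverse
temperature gives, with $z=e^{-2\beta_ny}$ and uniformly for large $y$,
\begin{equation*}
\tilde k_n(y)-k_n(y)=\mathrm{const}+(\tilde P_n-P_n)(z)
+\frac{\Delta_n}{\tb_n}\,y\,\tilde p_n(z)+O(\Delta_n^2).
\end{equation*}
Take $\xi$ from Lemma \ref{kernel}, for $j$, $\rho/2$, $\beta_n$ and
$\eta=\Delta_n^2$. For large $n$ we have $\|\xi\|_\infty\le|\Delta_n|^{-\eps}$,
and therefore
\begin{equation*}
|\Delta_n|^{-\eps}\|\tilde k_n-k_n\|\ge
\Bigl|\int\xi\,(\tilde k_n-k_n)\,d\gamma\Bigr|
\ge c|\Delta_n|-C|\Delta_n|^{2-\eps}.
\end{equation*}
This contradicts \eqref{tooclose} and proves (a).

If (b) fails, the same compactness argument gives a nonzero $h\in\cS_\infty$ and
a nonconstant $k$ with $k'(y)=p(e^{-2\beta y})$. Since $\varphi$ has compact
support, $k$ is constant for large $y$. Hence $p\equiv0$, which is again a
contradiction.
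\end{proof}

\bigskip
\noindent{\bf Proof of Theorem \ref{main}.}
We may assume $\beta\ne\tb$. We attach a smoothing operator to each of the two
temperatures. Each will nearly fix the wall at its own temperature, while their
product is a strict contraction. The device is modelled on Trotter's formula for
two quadratic forms whose domains meet only in zero \cite{K}.

For $s>0$ define a symmetric operator $K_s$ on $\cH_0$ by
\begin{equation*}
(u,K_su)=\inf_{h\in\cS_\beta}\bigl(\|u-h\|^2+s\tn h^2\bigr).
\end{equation*}
The right-hand side is the squared distance from $(u,0)$ to a linear subspace of
$\cH_0\oplus\cS_\beta$, so it is indeed a quadratic form. We have
$0\le K_s\le1$, and $K_s/s$ is nonincreasing in $s$. Define $\tilde K_s$ in the
same way from $\tb$. If $\tb=\infty$, let $\tilde K_s$ instead be the projection
onto $\cH_0\ominus\cS_\infty$. Extend both operators by zero on the constants,
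and put $T_s=1-K_s$, $\tilde T_s=1-\tilde K_s$.

Let $\Lambda\ge1$. Put $s_0=c_0|\beta-\tb|^{2+\eps}$, or $s_0=c_0$ if
$\tb=\infty$. We claim that, if $c_0=c_0(\Lambda,\eps)$ is small enough,
\begin{equation}\label{contraction}
\|T_s\tilde T_su\|\le e^{-s\Lambda/6}\|u\|\qquad
\text{for all }u\in\cH_0\text{ and }s\le s_0 .
\end{equation}
Let $\|u\|=1$. If $(u,(K_s+\tilde K_s)u)<s\Lambda$, there are $h$ and $\tilde h$
as in Lemma \ref{separation}, both within distance $\sqrt{s\Lambda}\le\frac12$ of
$u$. For small $c_0$ this contradicts that lemma, applied with $\eps/2$. Thus
$(u,(K_s+\tilde K_s)u)\ge s\Lambda$. Now put $u_1=\tilde T_su$ and
$\ell=(u,\tilde K_su)+(u_1,K_su_1)$. Since $T_s^2\le T_s$ and
$\tilde T_s^2\le\tilde T_s$, we have $\|T_su_1\|^2\le1-\ell$. Since
$u=u_1+\tilde K_su$, we have $(u,K_su)\le2\ell$. Hence $3\ell\ge s\Lambda$, which
proves \eqref{contraction}.

The $L^2$ space of all couplings is the tensor product of one copy of $\cH$ for
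each even site. A subscript $v$ will indicate that an operator acts on the factor
at $v$. Let $F$ and $\tilde F$ be the wall free energies $\Delta F$ at $\beta$
and $\tb$, divided by $\sqrt{A(\beta)}$ and $\sqrt{A(\tb)}$ respectively. Then
\begin{equation*}
\sum_v(F,\cN_vF)=\sum_v(\tilde F,\cN_v\tilde F)=1,\qquad
q_T(\beta,\tb)=\sum_v(\cN_vF,\tilde F).
\end{equation*}
We use the Hoeffding decomposition into the orthogonal subspaces
$\bigotimes_{v\in S}\cH_0$, where $S$ runs over the sets of even sites. All the
operators above preserve these subspaces. Let $F_n$ be the part of $F$ with
$|S|=n$. By the Gaussian Poincar\'e inequality
\begin{equation}\label{poincare}
\sum_nn\|F_n\|^2=\sum_v\E\Var_vF\le1,\qquad\sum_nn\|\tilde F_n\|^2\le1 .
\end{equation}
Lemma \ref{star}, applied for each value of the couplings outside a star, gives
\begin{equation}\label{onebody}
\sum_v\|\cN_vF\|^2\le C,\qquad\sum_v(F,K_{s,v}F)\le Cs\quad\text{for all }s>0.
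\end{equation}

We first cut off the degree. Let $M=\cN\,1_{\{\cN\le m\}}$ and
$\mathbf M=\sum_vM_v$. By Cauchy--Schwarz and \eqref{onebody},
\begin{equation}\label{cutoff}
\Bigl|q_T(\beta,\tb)-\sum_{n\ge1}(F_n,\mathbf M\tilde F_n)\Bigr|\le
\Bigl(\sum_v(F,(\cN_v-M_v)F)\Bigr)^{1/2}\le\frac C{\sqrt m}.
\end{equation}
On the part with $|S|=n$, the norm of $\mathbf M$ is at most $mn$.

Next we smooth this part with the parameter $s_n=\theta/n$, where
$0<\theta\le1$. Let $\mathbf T_n=\bigotimes_vT_{s_n}$ and
$\tilde{\mathbf T}_n=\bigotimes_v\tilde T_{s_n}$. Then
$(1-\mathbf T_n)^2\le1-\mathbf T_n\le\sum_vK_{s_n,v}$. If $s_*$ is the smallest
of the finitely many $s_n$, we also have $nK_{s_n}\le\theta K_{s_*}/s_*$. So by
\eqref{onebody}
\begin{equation}\label{smoothing}
\sum_{n\ge1}n\|F_n-\mathbf T_nF_n\|^2\le
\frac\theta{s_*}\sum_v(F,K_{s_*,v}F)\le C\theta .
\end{equation}
The same bound holds for $\tilde F$ and $\tilde{\mathbf T}_n$. For $\tb=\infty$
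the left-hand side is zero.

Let $n_0=\max(2,1/s_0)$ and $n\ge n_0$. For $|S|=n$ and $v\in S$, the operator
$\mathbf T_nM_v\tilde{\mathbf T}_n$ acts as $T_{s_n}\tilde T_{s_n}$ on $n-1$ of
the factors $\cH_0$. Hence \eqref{contraction} gives
\begin{equation*}
|(\mathbf T_nF_n,\mathbf M\tilde{\mathbf T}_n\tilde F_n)|\le
mn\,e^{-\theta\Lambda/12}\|F_n\|\,\|\tilde F_n\| .
\end{equation*}
With \eqref{poincare}, \eqref{smoothing} and Cauchy--Schwarz we obtain
\begin{equation}\label{high}
\sum_{n\ge n_0}|(F_n,\mathbf M\tilde F_n)|\le
m\,e^{-\theta\Lambda/12}+Cm\sqrt\theta .
\end{equation}

It remains to treat $n<n_0$. Let $n(\alpha)\le|\alpha|$ be the number of stars
which meet the support of the Hermite index $\alpha$, and let $B\ge1$. We
separate the indices with $|\alpha|>Bn(\alpha)$ from the others and use the
formula for $q_J$ in \eqref{gauge}:
\begin{equation*}
\sum_{n<n_0}n\|F_n\|^2\le\frac1B+\sum_{|\alpha|\le Bn_0}|\alpha|\hat F_\alpha^2
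\le\frac1B+3\,q_J\Bigl(\beta,\frac1{Bn_0}\Bigr).
\end{equation*}
The terms with $n<n_0$ in \eqref{cutoff} add up to at most $m$ times the square
root of this. Altogether
\begin{equation*}
|q_T(\beta,\tb)|\le\frac C{\sqrt m}+Cm\sqrt\theta+m\,e^{-\theta\Lambda/12}
+\frac m{\sqrt B}+2m\sqrt{q_J\bigl(\beta,1/(Bn_0)\bigr)},
\end{equation*}
where $C$ depends only on $d$ and $I$. Choose first $m$, then $\theta$ and $B$,
and then $\Lambda$, so that each of the first four terms is at most $\delta/4$.
For $\tb\in I$ we have $1/(Bn_0)\ge c|\beta-\tb|^{2+\eps}$, and $q_J$ is
decreasing in $t$, so \eqref{mainineq} follows. For $\tb=\infty$ the number
$Bn_0$ does not depend on $L$, and the last term tends to zero by \eqref{gauge}.
Since $\delta$ and $\eps$ are arbitrary, both limits in the theorem follow. \qed

\bigskip
\noindent{\bf Good bonds.}
For the other two theorems we test the temperature derivative directly against
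the function of Lemma \ref{kernel}.

Fix $M_0\ge1$, to be chosen depending only on $d$. Call a bond {\em good} if the
other $2d-1$ couplings in its star are at most $M_0$ in absolute value. Split
$\cE$ into $2d$ perfect matchings $\cE_1,\dots,\cE_{2d}$, according to the
direction in which a bond leaves its even endpoint. The set $G_i$ of good bonds
in $\cE_i$ is determined by the absolute values of the couplings outside
$\cE_i$. Let $G$ be one of the $G_i$, let $\E_e$ denote the average over $J_e$,
and put
\begin{equation*}
z_e=e^{-2\beta J_e},\qquad\kappa_0=e^{4d\beta_+M_0},\qquad\rho=\frac1{4\kappa_0}.
\end{equation*}
For $e\in G$, the partition function $Z$ is a multiple of
$e^{\beta J_e}(1+\kappa_ez_e)$, where neither the multiple nor $\kappa_e$ depends
on $J_e$. Flipping the even endpoint of $e$ shows that
$\kappa_0^{-1}\le\kappa_e\le\kappa_0$. We need two facts.

\medskip

1) If $|O|\le1$, then
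$\langle O\rangle_\beta=(O^++O^-\kappa_ez_e)/(1+\kappa_ez_e)$, where
$O^\pm\in[-1,1]$ are the averages conditioned on $\sigma_e=\pm1$. In particular
$\langle O\rangle_\beta$ is holomorphic in $z_e$, and bounded by $2$, in the disc
$|z_e|<\rho$.

2) If $e'\in G$ and $e'\ne e$, then
$\kappa_{e'}=\bar\kappa\,(1+\kappa^-z_e)/(1+\kappa^+z_e)$, where
$\bar\kappa,\kappa^\pm\in[\kappa_0^{-1},\kappa_0]$ do not depend on $J_e$.
Indeed, $\kappa_{e'}$ is the ratio of the partition functions without the bond
$e'$, restricted to $\sigma_{e'}=-1$ and to $\sigma_{e'}=1$. Flipping the even
endpoint of $e$ preserves these restrictions, and $\bar\kappa$ is the limit of
$\kappa_{e'}$ as $J_e\to\infty$.

\medskip
\noindent
The same facts hold in the antiperiodic system, with numbers $\kappa_e^*$. From
now on $\xi$ is the function of Lemma \ref{kernel} for $j=1$, the present $\rho$,
and $\eta$ equal to a fixed negative power of $L$. Thus
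$\Xi=\max(1,\|\xi\|_\infty)=L^{o(1)}$.

\bigskip
\noindent{\bf Proof of Theorem \ref{entropy}.}
Write $X=X_\beta$ and $A=A(\beta)$, and take $\eta=L^{-3d}$. When the couplings
of a star lie in $[-1,1]^{2d}$, all its bonds are good. So Lemma \ref{star} and
the Poincar\'e inequality on this cube give
\begin{equation}\label{insertion}
\E\sum_{e\in\cE}(1+J_e^2)w_e^2\le C\sum_{i=1}^{2d}\E\sum_{e\in G_i}w_e^2\le CA .
\end{equation}
Choose $G=G_i$ with $\E\sum_{e\in G}w_e^2\ge cA$. For $e\in G$ put
$a_e=2(\kappa_e^*-\kappa_e)$. As functions of $J_e$,
\begin{equation}\label{oneedge}
w_e=\frac{a_ez_e}{(1+\kappa_ez_e)(1+\kappa_e^*z_e)},\qquad
X=\mathrm{const}+\log\frac{1+\kappa_ez_e}{1+\kappa_e^*z_e}.
\end{equation}
It follows that $|w_e|\le C|a_e|$, that $a_e^2\le C\,\E_ew_e^2$, and that
$a_e^2\le C\,\E_eX^2$. Hence $A_G=\E\sum_{e\in G}a_e^2$ lies between $cA$ and
$CA$, and $\E X^2\ge cA/N$.

Our test variable is $W=\sum_{e\in G}\xi(J_e)a_e$. Fix $e\in G$, and let $V$ be
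either $w_{e'}$ with $e'\in\cE\setminus\{e\}$, or $a_{e'}$ with
$e'\in G\setminus\{e\}$. By 1) and 2), $V$ is a polynomial of degree at most two
in $z_e$, divided by $(1+\kappa z_e)(1+\kappa'z_e)$ for some
$\kappa,\kappa'\in[\kappa_0^{-1},\kappa_0]$. All norms on such polynomials are
equivalent, so $\sup_{|z_e|<\rho}|V|\le C(\E_eV^2)^{1/2}$. Lemma \ref{kernel}
then gives
\begin{equation}\label{invisible}
|\E_e[\xi(J_e)V]|\le C\eta\,(\E_eV^2)^{1/2}.
\end{equation}
By \eqref{oneedge}, the same lemma also gives
\begin{equation}\label{visible}
\E_e[\xi(J_e)J_ew_e]=(1+O(\eta))\,a_e,\qquad|\E_e[\xi(J_e)X]|\le C\eta|a_e| .
\end{equation}
Recall that $a_e$ does not depend on $J_e$ and that
$\Delta E=\sum_{e'}J_{e'}w_{e'}$. From \eqref{insertion}, \eqref{invisible},
\eqref{visible} and Cauchy--Schwarz we get
\begin{gather*}
\E W^2\le(\Xi^2+C\eta N\Xi)A_G,\qquad|\E[WX]|\le C\eta A_G,\\
\E[W\Delta E]=(1+O(\eta N))A_G .
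\end{gather*}
It suffices to consider the $\lambda$ which minimizes $\E(\Delta E-\lambda X)^2$.
By \eqref{insertion} it satisfies
$\lambda^2\le\E(\Delta E)^2/\E X^2\le CN^2$. For large $L$ we therefore have
$\E[W(\Delta E-\lambda X)]\ge A_G/2$ and $\E W^2\le2\Xi^2A_G$. One more
application of Cauchy--Schwarz gives
\begin{equation*}
\E(\Delta E-\lambda X)^2\ge\frac{A_G}{8\Xi^2}\ge L^{-\eps}A .
\end{equation*}
Since $X=\beta\Delta F$, this is the claim. \qed

\bigskip
\noindent{\bf Proof of Theorem \ref{variation}.}
Let $f=\langle\sigma_x\sigma_y\rangle_\beta$ and
$Y=\partial_\beta f=\sum_{e\in\cE}J_ec_e$, where $c_e$ is the Gibbs covariance of
$\sigma_x\sigma_y$ and $\sigma_e$. Given the couplings outside $G=G_i$, let
$f=\sum_{S\subset G}f_S$ be the Hoeffding decomposition with respect to the
single couplings in $G$. Put
\begin{equation*}
\Phi_i=\E\sum_{S\subset G_i}|S|^{1/2}f_S^2 .
\end{equation*}
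We bound $\sum_i\Phi_i$ from below by gauge symmetry, and each $\Phi_i$ from
above in terms of $\E|Y|$.

For the lower bound, write
$f=\sum_{U\subset\cE}\hat f_U\prod_{e\in U}\operatorname{sgn}J_e$, where the
$\hat f_U$ depend only on the absolute values of the couplings and
$\sum_U\hat f_U^2\le1$. The projection onto functions odd in $J_e$ commutes with
$1-\E_e$ and is dominated by it. Therefore
$\Phi_i\ge\E\sum_U|U\cap G_i|^{1/2}\hat f_U^2$. Reversing all couplings at one
site changes the sign of $f$ if the site is $x$ or $y$, and leaves $f$ unchanged
otherwise. So $\hat f_U=0$ unless $x$ and $y$ are exactly the sites of odd degree
in $U$, and then $U$ contains a self-avoiding path of $r$ bonds starting at $x$.

Call an even site bad if some coupling in its star exceeds $M_0$ in absolute
value. These events are independent, with a probability $p$ which tends to $0$ as
$M_0\to\infty$. A path as above visits between $r/2$ and $r$ even sites. The
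probability that some such path visits $r/4$ or more bad sites is at most
$(2d)^r2^rp^{r/4}$, and we fix $M_0$ so that this is at most $e^{-r}$. Outside
this event every such path contains at least $r/4$ good bonds. Hence
\begin{equation}\label{lower}
\sum_i\Phi_i\ge\tfrac12\sqrt r\,(\E f^2-e^{-r}).
\end{equation}

For the upper bound we build the test variable from a smoothed version of $f$, as
in semigroup proofs of isoperimetric inequalities \cite{L}; compare also
\cite{EKLM}. Let $0<t\le\frac12$, and let $\tilde J$ be obtained from $J$ by
resampling each coupling in $G$ independently with probability $t$. For $e\in G$
and $\zeta\in\R$ put
\begin{equation*}
u_e(\zeta)=\sum_{S\ni e}(1-t)^{|S|-1}f_S\big|_{J_e=\zeta} .
\end{equation*}
This is the expectation of $f(\tilde J)$, given $J$ and given that $e$ is
resampled to the value $\zeta$, minus its average over $\zeta$. Given $J$, the
variables $V_e=1_{\{e\text{ resampled}\}}u_e(\tilde J_e)$ are independent and
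centred, and both $f(\tilde J)V_e$ and $V_e^2$ have mean $t\int u_e^2d\gamma$. By
Bessel's inequality $t\sum_e\int u_e^2d\gamma\le1$.

By 1), $f=f^+-(f^+-f^-)\chi_e(J_e)$ with
$\chi_e(\zeta)=\kappa_ee^{-2\beta\zeta}/(1+\kappa_ee^{-2\beta\zeta})$. Hence
\begin{equation*}
c_e=\frac{\tau_ez_e}{(1+\kappa_ez_e)^2},\qquad\tau_e=2\kappa_e(f^+-f^-).
\end{equation*}
This time we take $W=\sum_{e\in G}\xi(J_e)a_e$ with
\begin{equation*}
a_e=-\frac{\sqrt t}{2\kappa_e}\int\chi_eu_e\,d\gamma .
\end{equation*}
Then $a_e$ does not depend on $J_e$, we have $\sum_ea_e^2\le C$, and
$\tau_ea_e=\sqrt t\,\E_e[f\,u_e(J_e)]$. For $e'\in G\setminus\{e\}$, the function
$a_{e'}$ is holomorphic in $z_e$, and bounded by $C$, in the disc $|z_e|<\rho$.
Indeed, $u_{e'}$ is an average of differences of values of $f$, to which 1)
applies. By 2), $\kappa_{e'}$ has positive real part and modulus at least $c$ in
the disc, so that $|\chi_{e'}|\le1$. By 1), every $c_{e'}$ is holomorphic and
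bounded there as well. Lemma \ref{kernel} therefore gives
\begin{equation}\label{tested}
\E[WY]=\sqrt t\;\E\sum_S|S|(1-t)^{|S|-1}f_S^2+O(\eta N^2).
\end{equation}

Let $m\ge4$ be even, and expand $\E W^m$. By Lemma \ref{kernel}, a term in which
some bond occurs exactly once is at most $C^m\eta\,\Xi^{m-1}$ in absolute value.
Since $\sum_ea_e^2\le C$, the other terms add up to at most $C_m\Xi^m$. Choosing
$\eta=N^{-m}L^{-b}$, we get $\|W\|_m\le C_m\Xi$. Since $\|Y\|_2\le N$, H\"older's
inequality yields
\begin{equation*}
\E[WY]\le\|W\|_m\|Y\|_1^{1-2/m}\|Y\|_2^{2/m}\le C_m\Xi N^{2/m}(\E|Y|)^{1-2/m}.
\end{equation*}
Now sum \eqref{tested} over $t=2^{-l}$, $1\le l\le1+\log_2N$. For every nonempty
$S$ one of these values has $\frac12\le t|S|<1$, and then
$\sqrt t\,|S|(1-t)^{|S|-1}\ge c|S|^{1/2}$. Consequently
\begin{equation}\label{upper}
\Phi_i\le C_m\log N\,\Bigl(\Xi N^{2/m}(\E|Y|)^{1-2/m}+\eta N^2\Bigr).
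\end{equation}

We may assume that $\Theta=\sqrt r\,\E f^2$ is at least $L^{-b}$, as otherwise
there is nothing to prove. The terms $\sqrt r\,e^{-r}$ and $\eta N^2\log N$ are
then negligible compared with $\Theta$. For large $L$, \eqref{lower} and
\eqref{upper} give $\Theta\le L^{3d/m}(\E|Y|)^{1-2/m}$, and so
\begin{equation*}
\E|Y|\ge\Theta\,L^{-(2b+3d)/(m-2)}.
\end{equation*}
Taking $m$ large completes the proof. \qed

\section{Final remarks and conclusion}

We have shown that the domain walls of the Gaussian Edwards--Anderson model
depend chaotically on the temperature, and that their energy and entropy nearly
cancel, as the droplet theory requires. No hypothesis on the number or the
structure of the pure states is used, so the results hold whether or not replica
symmetry is broken.

The exponent $\frac12$ is not expected to be optimal; simulations suggest a value
close to $1$ in three dimensions \cite{KK}. By \eqref{mainineq}, any better
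exponent for the response of the wall to a perturbation of the couplings carries
over at once to the temperature.

The proof of \eqref{mainineq} uses only the form \eqref{shape} and a lower bound
on the Hermite degree. It therefore also applies when $Z$ and $Z^*$ are replaced
by the periodic partition functions restricted to $\sigma_x\sigma_y=1$ and
$\sigma_x\sigma_y=-1$, for two odd sites $x\ne y$. The vector $w$ then describes
the boundary of the droplet which separates $x$ from $y$, and their distance
takes the place of $L$.

Theorem \ref{main} concerns the mean of a signed overlap, and does not say that
the two walls are geometrically disjoint. Also, $q_T$ weights each term of the
expansion of $\Delta F$ by its degree. We have not excluded that most of the
variance of $\Delta F$, or of $\langle\sigma_x\sigma_y\rangle_\beta$, lies in
terms which carry a negligible share of this weight and do not change with the
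temperature. For this reason the decorrelation of $\Delta F$ itself and the
vanishing of the site overlap are left open. So is the case of $\pm1$ couplings,
where there is no continuous variable in which to locate a pole.

\end{document}
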